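\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,cite}

\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Or}{{\cal O}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{Structure and statistics of shocks\\ in exclusion processes with finite range jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We consider the exclusion process on $\Z$ with an irreducible jump law of finite range and non-zero mean, and prove that its shocks are microscopically sharp. For any initial data with a hydrodynamic profile, and at any point where exactly two characteristics meet, the two Bernoulli phases are separated by a layer whose width is of order one. For two-sided Bernoulli initial data, the second class particle marks this layer, it has Gaussian fluctuations, and the law near its mean position converges to a mixture of the two phases. The corresponding classical theorems require nearest neighbor jumps. We use no exact formulas: the representation of the TASEP height as a minimum is recovered approximately and then iterated over scales.
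\end{abstract}

\section{Introduction and main results}
The exclusion process is a standard model for the transport of interacting particles~\cite{Li85}. Its state is an element $\eta\in\{0,1\}^\Z$, and the site $x$ is occupied if $\eta(x)=1$. A particle at $x$ attempts a jump to $x+z$ at rate $p(z)$, and the attempt fails if that site is occupied. We assume throughout that
\begin{equation}\label{eqP}
\begin{gathered}
p(z)=0\textrm{ for }|z|>R,\qquad \textstyle\sum_z z\,p(z)=1,\\
1\textrm{ or }-1\textrm{ is a sum of (possibly repeated) elements of }\{z\,|\,p(z)>0\}.
\end{gathered}
\end{equation}
Up to a reflection and a change of the time unit, the second condition says that the drift is not zero. The third one is the usual irreducibility. The Bernoulli measures $\nu_\rho$ are stationary and carry the current $j(\rho)=\rho(1-\rho)$. The case $R=1$ is the ASEP, which is called TASEP if $p(-1)=0$.

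On the Euler scale the density follows the entropy solution of $\partial_t\rho+\partial_x j(\rho)=0$~\cite{Re91}. This solution can jump from a value $\rho_-$ to a larger value $\rho_+$. The hydrodynamic limit only tells us that such a shock has width $o(t)$ at time $t$. For $R=1$ and two-sided Bernoulli initial data, the width is known to be of order one and the shock is marked by a second class particle~\cite{FKS91,Fe92}. The stationary law seen from this particle is explicit~\cite{DJLS93,DLS97}, and its position is asymptotically Gaussian~\cite{GP90,FF94}. At the mean position of the shock the process converges to a mixture of $\nu_{\rho_-}$ and $\nu_{\rho_+}$~\cite{ABL88,FF94}, as conjectured by Liggett~\cite{Li75}. For TASEP with deterministic initial data the fluctuations are of order $t^{1/3}$~\cite{FN15}.

These proofs rely on exact formulas or on couplings in which particles cannot jump over each other. For $R\geq 2$ it is known that the second class particle follows the shock macroscopically~\cite{Re95} and that local equilibrium holds away from shocks~\cite{BaM06}. The closest earlier result concerns the pair $\rho_-=0$, $\rho_+=1$, for which both phases are frozen: stationary blocking measures were constructed for special rates in~\cite{FLS01} and in general by Bramson and Mountford~\cite{BrM02}. For the other pairs of densities, the existence of a microscopic shock and the law of its position have, to our knowledge, remained open. The recent scaling limits in~\cite{ACH24} are for $R=1$. Those for $R\geq2$ in~\cite{QS23,DZ24} are taken around a single density and do not resolve distances of order one.

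Our starting point is the treatment of merging shocks in TASEP by Ferrari and Nejjar~\cite{FN20}. Using the variational formula of~\cite{Se98}, they write the solution as a minimum of constant density problems, one for each incoming characteristic, and localize the backwards path of each problem near its characteristic. They also observe that already for ASEP the minimum is only an upper bound.

We show that under \eqref{eqP} the minimum is still correct up to a small error, and that this is enough. For arbitrary initial data, the height after time $T$ is a minimum over straight backwards paths up to an error $T^{3/4}$. Near a shock, these paths are confined to the two characteristic directions. We restart the argument at times closer and closer to the final one. Each restart makes the shock thinner, while the losses in the directions are summable. For Bernoulli data we compare with the minimum of two stationary heights and push the error below $t^{1/2}$, which gives the fluctuations.

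Several tools are adapted from earlier work. Approximate monotonicity of heights goes back to~\cite{BrM02}, see also~\cite{BGRS02,DZ24}. Our stationary estimate is a quantitative Boltzmann--Gibbs principle in the manner of~\cite{Go08,GJ14}. The barrier arguments follow the theory of monotone schemes~\cite{CL84}, and the iteration over scales is modeled on large scale regularity in homogenization~\cite{AL87,AS16}. We prove the versions that we need.

\subsubsection*{The main results}
The height function satisfies $h_t(x-1)-h_t(x)=\eta_t(x)$, and $h_t(x)-h_0(x)$ is the net number of jumps over the bond $(x,x+1)$ up to time $t$. We interpolate it linearly. A \emph{profile} is a Lipschitz function on $\R$ with slopes in $[-1,0]$. The macroscopic evolution of a profile $f$ is given by the Hopf--Lax formula
\begin{equation}\label{eqHL}
S_tf(x)=\min_{y\in\R}\Big\{f(y)+\frac{(y-x+t)^2}{4t}\Big\}.
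\end{equation}
A minimizer $y$ is the foot of a characteristic through $(x,t)$, whose \emph{density} is $(y-x+t)/2t\in[0,1]$. For $0\leq\rho_-<\rho_+\leq1$ we set
\begin{equation}
\Delta=\rho_+-\rho_-,\quad \rho_*=\frac{\rho_-+\rho_+}{2},\quad v=1-\rho_--\rho_+,\quad \sigma^2=\frac{j(\rho_-)+j(\rho_+)}{\Delta}.
\end{equation}
Finally, $\theta_x\eta=\eta(x+\cdot)$ denotes the shift.

\begin{thm}\label{ThmSharp}
Consider a sequence of initial conditions, deterministic or random, such that $N^{-1}h_0(N\cdot)$ converges to a profile $f$ locally uniformly in probability. Let $t_0>0$ and suppose that exactly two characteristics arrive at $(x_0,t_0)$, with densities $\rho_-<\rho_+$. Fix a sufficiently small $r_0>0$ and let $X_N$ be the leftmost maximizer of $h_{Nt_0}(x)+\rho_*x$ among the integers with $|x-Nx_0|\leq r_0N$. Then the following holds for both signs.
\begin{itemize}
\item[(a)] For all $\e,A>0$ there are $r,C>0$ such that for all $n\geq1$,
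\begin{equation}
\limsup_{N\to\infty}\Pb\Big(\max_{n\leq m\leq rN}\Big|\frac1m\sum_{x=1}^m\eta_{Nt_0}(X_N\pm x)-\rho_\pm\Big|>\e\Big)\leq Cn^{-A}.
\end{equation}
\item[(b)] For every local function $F$,
\begin{equation}
\lim_{n\to\infty}\limsup_{N\to\infty}\E\Big|\frac1n\sum_{x=1}^nF(\theta_{X_N\pm x}\eta_{Nt_0})-\nu_{\rho_\pm}(F)\Big|=0.
\end{equation}
\end{itemize}
\end{thm}

Since $N\to\infty$ is taken first, the transition from one phase to the other takes place within a distance of order one from $X_N$.

Next let $\eta_0$ have the product law with density $\rho_-$ on $\{x\leq0\}$ and $\rho_+$ on $\{x>0\}$. Setting $\eta_0(0)$ equal to $0$ or to $1$ gives two processes which, run with the same clocks, differ at exactly one site $Q_t$. This is the second class particle.

\begin{thm}\label{ThmFluct}
Consider this initial condition, with any $0\leq\rho_-<\rho_+\leq1$.
\begin{itemize}
\item[(a)] For every local function $F$,
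\begin{equation}\label{eqMicro}
\lim_{n\to\infty}\sup_{t\geq0}\E\Big|\frac1n\sum_{x=1}^nF(\theta_{Q_t\pm x}\eta_t)-\nu_{\rho_\pm}(F)\Big|=0.
\end{equation}
\item[(b)] Let $\Sigma_t=\sum_{|x|\leq\Delta t}(\eta_0(x)-\E\eta_0(x))$. For every $\beta>5/12$,
\begin{equation}
\lim_{t\to\infty}t^{-\beta}\big(Q_t-vt+\Sigma_t/\Delta\big)=0\quad\textrm{in probability}.
\end{equation}
In particular, $N^{-1/2}(Q_{Nt}-vNt)$ converges in finite-dimensional distributions to a Brownian motion with variance $\sigma^2t$.
\item[(c)] Let $\sigma>0$ and $a\in\R$. As $t\to\infty$, the law of $\theta_{\lfloor vt+a\sqrt t\rfloor}\eta_t$ converges to
\begin{equation}
(1-q)\,\nu_{\rho_-}+q\,\nu_{\rho_+},\qquad q=\frac1{\sqrt{2\pi}}\int_{-\infty}^{a/\sigma}e^{-z^2/2}\,dz.
\end{equation}
\end{itemize}
\end{thm}

Part (b) extends the theorem of Ferrari and Fontes~\cite{FF94}. Part (c) with $v=0$ and $a=0$ is Liggett's conjectured limit $\frac12\nu_{\rho_-}+\frac12\nu_{\rho_+}$, now for jumps of any finite range. Part (a) yields a traveling wave for every pair of densities.

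\begin{cor}
For all $0\leq\rho_-<\rho_+\leq1$, the process seen from a second class particle has a stationary measure $\mu$ such that $\frac1n\sum_{x=1}^n\theta_{\pm x}\mu\to\nu_{\rho_\pm}$ weakly.
\end{cor}
\begin{proof}
This is a Feller process on a compact space, so any limit point $\mu$ of the time averages of its law is stationary. For fixed $n$ the expectation in \eqref{eqMicro} is that of a local function, and hence $\mu$ inherits the bound.
\end{proof}

We do not prove that $\mu$ is unique, and the exponent $5/12$ is not expected to be optimal.

\paragraph{Outline.} Section~\ref{SectFixed} compares a general exclusion process with stationary ones and derives the approximate minimum formula. Theorem~\ref{ThmSharp} is proven in Section~\ref{SectSharp} and Theorem~\ref{ThmFluct} in Section~\ref{SectFluct}. Two elementary estimates are collected in the appendix.

\section{Comparison with fixed density}\label{SectFixed}
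Each ordered pair $(x,x+z)$ carries a Poisson clock of rate $p(z)$, and all processes use the same clocks. This coupling preserves the sitewise order. A \emph{discrepancy} between two processes $\eta,\eta'$ is a site where they differ, and its sign is that of $\eta-\eta'$. Discrepancies move and annihilate in pairs of opposite sign, but are never created.

An event depending on a scale $\tau\geq1$ holds \emph{with overwhelming probability} (w.o.p.) if, for every $A$, it fails with probability at most $C_A\tau^{-A}$. Constants may depend on $p$, on exponents such as $\e$ and, in later sections, on $\rho_\pm$. They never depend on the initial condition, on the location or on a variable density $\rho$. Polynomially many such events hold simultaneously w.o.p. The constant $K\geq1$ is the bound on the speed of propagation from Lemma~\ref{lemSpeed}.

\subsubsection*{Approximate monotonicity}
For $R\geq2$ the coupling does not preserve the order of height functions. The violation is however small.

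\begin{lem}\label{lemComp}
Let $\e>0$. For any two initial conditions and $y\in\Z$, w.o.p.
\begin{equation}
h_\tau(y)-h'_\tau(y)\leq\max_{|x-y|\leq K\tau}\big(h_0(x)-h'_0(x)\big)+\tau^\e.
\end{equation}
\end{lem}
\begin{proof}
Call the maximum $a$ and let $D=h-h'-a$. By Lemma~\ref{lemSpeed} we may assume that both initial heights are constant on either side of the window. Then $D_0\leq0$, there are at most $2K\tau$ discrepancies, and the values $D(\pm\infty)\leq0$ do not change in time. For a small $b>0$ define
\begin{equation}
\Phi=\sum_{x\textrm{ discrepancy}}e^{b\min\{D(x-1),D(x)\}}.
\end{equation}
We have $\Phi_0\leq2K\tau$, and $\Phi\geq e^{b(D(y)-1)}$ whenever $D(y)>0$. The constants below do not depend on $b$.

A ring of the clock $(x,x')$ changes $D$ only if exactly one of the two processes jumps. Then $D$ changes by one between $x$ and $x'$, and there are two possibilities.

\emph{Case 1: a discrepancy moves from one of the two sites to the other.} If it passes no discrepancy of the opposite sign, then $D$ is monotone on this stretch before and after the move, with the same end values, and $\Phi$ is unchanged. Otherwise at most $R$ terms of $\Phi$ change, each by a factor $e^{\Or(b)}$. So $\Phi$ increases by at most $Cb\,e^{bD(x)}$.

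\emph{Case 2: two discrepancies annihilate.} Two terms disappear and the others change as in Case~1. For small $b$, $\Phi$ decreases by at least $e^{bD(x)}$.

Let $\Gamma_+$ be the sum of all increases of $\Phi$, and $\Gamma_-$ the sum of all decreases due to Case~2. Then $\Gamma_-\leq\Phi_0+\Gamma_+$. Also, $\Gamma_-$ is bounded, because both $D$ and the number of annihilations are bounded from above. Let $Z_s$ be the sum of $e^{bD_s(x)}$ over those $x$ for which $[x,x+R]$ contains discrepancies of both signs at time $s$. By Case~1,
\begin{equation}\label{eqGain}
\E\Gamma_+\leq Cb\int_0^\infty\E Z_s\,ds.
\end{equation}

Consider such an $x$. By \eqref{eqP}, two opposite discrepancies in $[x,x+R]$ are joined, in one of the two directions, by a self-avoiding path of bounded length made of jumps with positive rate. It has a subpath $x_0,\ldots,x_n$ with opposite discrepancies at its ends and none in between. A bounded sequence of rings annihilates them. Indeed, for $n=1$ the ring $(x_0,x_1)$ does so. For $n>1$, if all interior sites are empty, the ring $(x_0,x_1)$ moves the first discrepancy to $x_1$. Otherwise we advance the last interior particle to $x_{n-1}$, after which the ring $(x_{n-1},x_n)$ moves the second discrepancy to $x_{n-1}$. In both situations $n$ is reduced by one.

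With probability at least $c>0$, these are the only rings near $x$ during $[s,s+1]$ and they occur in the right order. Then $\Gamma_-$ gains at least $ce^{bD_s(x)}$. Each annihilation is counted for boundedly many $x$, so $\int_0^\infty\E Z_s\,ds\leq C\,\E\Gamma_-$. For small $b$, \eqref{eqGain} now gives $\E\Gamma_+\leq\frac12\E\Gamma_-$, and thus $\E\Gamma_+\leq\Phi_0$. Hence $\E\Phi_\tau\leq4K\tau$, and the claim follows from Markov's inequality.
\end{proof}

\subsubsection*{Transport along characteristics}
For a process started from $\nu_\rho$ we write $\bar\eta=\eta-\rho$ and $\bar h_s(x)=h_s(x)+\rho x-j(\rho)s$. The next estimate plays the role that slow decorrelation has in~\cite{FN20}. What matters is that its exponent is smaller than $1/2$.

\begin{prop}\label{propStat}
Let $\e>0$, $\rho\in[0,1]$ and let $\eta_0$ have law $\nu_\rho$. Then w.o.p.
\begin{equation}
|\bar h_\tau(y)-\bar h_0(y-(1-2\rho)\tau)|\leq\tau^{5/12+\e}.
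\end{equation}
\end{prop}
\begin{proof}
Let $w=1-2\rho$. Up to a bounded error we may take $y=w\tau$ and $h_0(0)=0$. Set $\ell=\tau^{5/6}$ and $m=\lceil\tau^{1/3}\rceil$. Take a smooth probability density $\varphi$ supported in $[-1,1]$ and define
\begin{equation}
\varphi_s(x)=\ell^{-1}\varphi((x-ws)/\ell),\qquad Y_s=\sum_x\varphi_s(x)\bar h_s(x).
\end{equation}
We have $\sum_x\varphi_s(x)=1+\Or(\ell^{-2})$, and w.o.p.\ all heights involved up to time $\tau$ are $\Or(\tau)$. By stationarity and Lemma~\ref{lemWalk}, w.o.p.\ $|Y_s-\bar h_s(ws)|\leq\tau^\e\sqrt\ell=\tau^{5/12+\e}$ for $s\in\{0,\tau\}$. It remains to bound $Y_\tau-Y_0$.

The instantaneous current over the bond $(x,x+1)$ is
\begin{equation}
J_x=\sum_{a\leq x<b}\big[p(b-a)\eta(a)(1-\eta(b))-p(a-b)\eta(b)(1-\eta(a))\big].
\end{equation}
The drift of $Y_s$ is $\sum_x\partial_s\varphi_s(x)\bar h_s(x)+\sum_x\varphi_s(x)(J_x-j(\rho))$. The martingale part has jumps $\Or(1/\ell)$ at rate $\Or(\ell)$, so all its $L^q$ norms are $\Or(\sqrt{\tau/\ell})$. Summation by parts gives
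\begin{equation}
\sum_x\partial_s\varphi_s(x)\bar h_s(x)=-w\sum_x\varphi_s(x)\bar\eta(x)+\Or(\tau/\ell^2).
\end{equation}
Next we insert $\eta(a)(1-\eta(b))=j(\rho)+(1-\rho)\bar\eta(a)-\rho\bar\eta(b)-\bar\eta(a)\bar\eta(b)$. A bounded shift of the argument of $\varphi_s$ costs $\Or(1/\ell)$, so
\begin{multline}
\sum_x\varphi_s(x)(J_x-j(\rho))=w\sum_x\varphi_s(x)\bar\eta(x)\\
-\sum_zz\,p(z)\sum_x\varphi_s(x)\bar\eta(x)\bar\eta(x+|z|)+\Or(1/\ell).
\end{multline}
The linear terms cancel and the error terms integrate to $\Or(\tau^{1/3})$.

To treat the quadratic terms, fix $1\leq z\leq R$ and let
\begin{equation}
U_x=\Big(\frac1m\sum_{i=0}^{m-1}\bar\eta(x-i)\Big)\Big(\frac1m\sum_{i=0}^{m-1}\bar\eta(x+z+i)\Big).
\end{equation}
Under $\nu_\rho$ these variables are centered, satisfy $\|U_x\|_q\leq C_q/m$, and are independent along each residue class modulo $2m+R$. The Marcinkiewicz--Zygmund inequality in each class gives $\|\sum_x\varphi_s(x)U_x\|_q\leq C_q(m\ell)^{-1/2}$. By stationarity, the time integral of this sum has $L^q$ norm at most $C_q\tau^{5/12}$.

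We are left with $V_s=\sum_x\varphi_s(x)(\bar\eta(x)\bar\eta(x+z)-U_x)$. Replacing one factor at a time and telescoping, we can write
\begin{equation}
V_s=\sum_xB_{s,x}(\eta)\,(\eta(x)-\eta(x+1)),
\end{equation}
where $B_{s,x}$ does not depend on $\eta(x)$ and $\eta(x+1)$, $|B_{s,x}|\leq Cm/\ell$, and only $\Or(\ell)$ terms are present. Let $\cal L$ be the generator. The Feynman--Kac bound~\cite[Appendix~1, Section~7]{KL99} states that for $\lambda\in\R$,
\begin{equation}\label{eqFK}
\log\E\,e^{\lambda\int_0^\tau V_s(\eta_s)ds}\leq\int_0^\tau\sup_g\big\{\lambda\nu_\rho(V_sg^2)+\nu_\rho(g{\cal L}g)\big\}\,ds,
\end{equation}
where $g$ runs over the local functions of norm one in $L^2(\nu_\rho)$. Denote by $g^{x,x'}$ the function $g$ composed with the exchange of the sites $x$ and $x'$. By \eqref{eqP}, the exchange of two neighbors is a product of boundedly many exchanges along jumps of positive rate. Therefore
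\begin{equation}
-\nu_\rho(g{\cal L}g)=\frac14\sum_{x,z'}p(z')\|g^{x,x+z'}-g\|_2^2\geq c\sum_x\|g^{x,x+1}-g\|_2^2.
\end{equation}
Exchanging $x$ and $x+1$ shows that the $x$th term of $\nu_\rho(V_sg^2)$ is bounded in modulus by $\|B_{s,x}\|_\infty\|g^{x,x+1}-g\|_2$. Thus \eqref{eqFK} is at most $C\lambda^2\tau m^2/\ell\leq C\lambda^2\tau^{5/6}$. Choosing $\lambda=\pm\tau^{-5/12}$ we get $|\int_0^\tau V_s\,ds|\leq\tau^{5/12+\e}$ w.o.p. Since $\e$ is arbitrary, the proof is complete.
\end{proof}

\subsubsection*{The minimum over backwards paths}
\begin{thm}[Approximate minimum formula]\label{thmMin}
For every initial condition and every $x$, w.o.p.\ in $T$,
\begin{equation}
|h_T(x)-S_Th_0(x)|\leq T^{3/4}.
\end{equation}
\end{thm}
\begin{proof}
We may take $x\in\Z$. Let $\rho\in[0,1]$ and $a\in\R$. Compare $h$ with a process started from $\nu_\rho$. Lemma~\ref{lemComp}, Proposition~\ref{propStat} and Lemma~\ref{lemWalk} show that if $h_0(z)\leq a-\rho z$ for $|z-y|\leq K\tau$, then w.o.p.
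\begin{equation}\label{eqLinear}
h_\tau(y)\leq a-\rho y+j(\rho)\tau+\tau^{1/2+\e}.
\end{equation}
The analogous lower bound holds too.

For $r>0$ let $G(w,r)=\max_{\rho\in[0,1]}\{rj(\rho)-\rho w\}$. This function is nondecreasing in $r$, is at least $\max\{0,-w\}$, and equals $(r-w)^2/4r$ for $|w|\leq r$. It solves $\partial_rG=j(-\partial_wG)$, and its second derivatives are bounded by $C/r$. For a profile $f$ one has $S_tf(x)=\min_y\{f(y)+G(x-y,t)\}$. Let $m=\lceil T^{1/3}\rceil$ and $\tau=T/m$, and let $y_0$ be a minimizer for $S_Th_0(x)$. Define
\begin{equation}
\begin{aligned}
\phi^+(z,s)&=h_0(y_0)+G(z-y_0,s+\tau),\\
\phi^-(z,s)&=S_Th_0(x)-G(x-z,T-s+\tau).
\end{aligned}
\end{equation}
Both functions solve $\partial_s\phi=j(-\partial_z\phi)$ and have slopes in $[-1,0]$. They satisfy $\phi^-\leq h_0\leq\phi^+$ at time $0$, and
\begin{equation}
\phi^+(x,T)\leq S_Th_0(x)+\tau/4,\qquad \phi^-(x,T)=S_Th_0(x)-\tau/4.
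\end{equation}

We propagate the inequality $h\leq\phi^+$ through the $m$ time steps of length $\tau$, in the cone $|z-x|\leq K(T-s)$. At each site of the cone we replace $\phi^+$ by its tangent plane, which has the form $a-\rho z+j(\rho)s$, and apply \eqref{eqLinear} with the Markov property. In the $i$th step the tangent plane is accurate up to $C\tau/i$. The same works for $\phi^-$, with the steps counted from the end. The accumulated error is w.o.p.\ at most $C\tau(1+\log m)+m\tau^{1/2+\e}=\Or(T^{2/3+\e})$.
\end{proof}

\subsubsection*{Local equilibrium}
The following lemma is a weak form of the local equilibrium proven in~\cite{BaM06}. We include the short argument.

\begin{lem}\label{lemLocEq}
For $\rho\in[0,1]$, a local function $F$ and $\delta>0$, there is a $\gamma>0$ with the following property. If $\tau\geq1/\gamma$ and $|h_0(x)-h_0(0)+\rho x|\leq\gamma\tau$ for $|x|\leq4K\tau$, then
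\begin{equation}
\E\Big|\frac1{\lfloor\tau\rfloor}\sum_{x=1}^{\lfloor\tau\rfloor}F(\theta_x\eta_\tau)-\nu_\rho(F)\Big|\leq\delta.
\end{equation}
\end{lem}
\begin{proof}
Take any sequence of such initial conditions with $\gamma\to0$ and $h_0(0)=0$. By Lemma~\ref{lemSpeed} we may assume that $h_0(x)+\rho x=o(\tau)$ uniformly on $\Z$. Let $\eta'$ start from $\nu_\rho$. Average the law of $(\theta_x\eta_s,\theta_x\eta'_s)$ over $|x|\leq3K\tau$ and $s\in[0,\tau]$. Any limit point is translation invariant and stationary for the coupled process. By Liggett's theorem~\cite{Li76}, under such a measure $\eta\leq\eta'$ or $\eta\geq\eta'$ almost surely, and each marginal is a mixture of Bernoulli measures.

By Theorem~\ref{thmMin}, the first marginal has mean density $\rho$ and mean current $j(\rho)$. As $j$ is strictly concave, it equals $\nu_\rho$. The two configurations are then ordered and have the same density, so they coincide. Hence the time average of the expected number of discrepancies in $[-3K\tau,3K\tau]$ is $o(\tau)$. By Lemma~\ref{lemSpeed}, w.o.p.\ every discrepancy lying in $[-2\tau,2\tau]$ at time $\tau$ was in the larger interval at all earlier times. So their expected number is $o(\tau)$, and the ergodic theorem for $\eta'_\tau$ concludes the proof.
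\end{proof}

\section{Proof of Theorem~\ref{ThmSharp}}\label{SectSharp}
The argument has three steps.
\begin{enumerate}
\item If a profile is close to a shock, the backwards paths in \eqref{eqHL} are confined to the two characteristic directions, see Lemma~\ref{lemLoc}.
\item Alternating this fact with Theorem~\ref{thmMin} on decreasing time scales turns a macroscopic shock into a microscopic one, see Proposition~\ref{propSharp}.
\item We apply this in a small macroscopic neighborhood of $(x_0,t_0)$.
\end{enumerate}

\paragraph{I. Localization of the backwards paths.}
We call a profile $f$ a \emph{$\delta$-shock on the interval $I$ with kink $\xi$} if, for almost every $x\in I$, we have $|f'(x)+\rho_-|\leq\delta$ when $x<\xi$ and $|f'(x)+\rho_+|\leq\delta$ when $x>\xi$. The model case is $\Lambda(x)=\min\{-\rho_-x,-\rho_+x\}$. The next lemma converts an error in the height into a small error in the slope.

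\begin{lem}[Localization]\label{lemLoc}
Let $f$ be a $\delta$-shock on $I$ with kink $\xi$. Let $g$ be a profile with $|g-f|\leq E$ on $I$, where $0<E\leq T$. Then $S_Tg$ is a $(\delta+3\sqrt{E/T})$-shock on $\{x\,|\,[x-2T,x+2T]\subset I\}$. Its kink $\xi'$ is determined by $g$ and $\xi$, and $|\xi'-\xi|\leq T$.
\end{lem}
\begin{proof}
Let $y(x)$ be the leftmost minimizer for $S_Tg(x)$ and let $\rho(x)$ be the density of that characteristic. Then $y(x)$ is nondecreasing, $|y(x)-x|\leq T$, and $(S_Tg)'=-\rho$ almost everywhere. Set $\xi'=\sup\{x\,|\,y(x)\leq\xi\}$, so that $|\xi'-\xi|\leq T$.

Fix $x$ in the smaller interval and write $y=y(x)$, $\rho=\rho(x)$. Minimality gives $g(y+w)-g(y)\geq-\rho w-w^2/4T$ for all $w$. Take $w=\pm\sqrt{ET}$ and replace $g$ by $f$. We find that the average of $-f'$ over $[y,y+\sqrt{ET}]$ is at most $\rho+3\sqrt{E/T}$, and that its average over $[y-\sqrt{ET},y]$ is at least $\rho-3\sqrt{E/T}$.

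If $x<\xi'$, then $y\leq\xi$. The first average is then at least $\rho_--\delta$ and the second one is at most $\rho_-+\delta$. Hence $|\rho-\rho_-|\leq\delta+3\sqrt{E/T}$. If $x>\xi'$, then $y>\xi$, and the same reasoning applies with $\rho_+$.
\end{proof}

\paragraph{II. Iteration over scales.}
Let $X$ be the leftmost integer maximizer of $h_t(x)+\rho_*x$ on $[-2t,2t]$. We measure the width of the shock by
\begin{equation}\label{eqW}
W=\max_{x\in\Z,\,|x|\leq5t}\big\{|h_t(X+x)-h_t(X)-\Lambda(x)|-7\e|x|\big\}.
\end{equation}
Note that $0\leq W\leq5t$.

\begin{prop}\label{propSharp}
Let $0<\e\leq\Delta/28$ and $t\geq1$. Assume that $h_0$ is deterministic and that $|h_0(x)-h_0(0)-\Lambda(x)|\leq\e^2t$ for $|x|\leq10t$.
\begin{itemize}
\item[(a)] For all $A$ and $n\geq1$, $\Pb(W>n)\leq C_{\e,A}\,n^{-A}$.
\item[(b)] For every local $F$ and $\delta>0$, if $\e$ is small enough, there is an $n_1$ such that for $n_1\leq n\leq t$,
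\begin{equation}
\E\Big|\frac1n\sum_{x=1}^nF(\theta_{X\pm x}\eta_t)-\nu_{\rho_\pm}(F)\Big|\leq\delta.
\end{equation}
\end{itemize}
The constants do not depend on $t$ or $h_0$.
\end{prop}
\begin{proof}
Let $s_1=t$ and $s_{i+1}=s_i^{7/8}$. We only use indices with $s_i\geq n_0$, where $n_0$ is a large constant depending on $\e$. The $i$th step runs from time $t-s_i$ to time $t-s_{i+1}$, and its length is $T_i\in[s_i/2,s_i]$. Set
\begin{equation}
f_0=h_0(0)+\Lambda,\qquad f_i=S_{T_i}h_{t-s_i}.
\end{equation}
Let $\xi_0=0$, and define $\xi_i$ from $\xi_{i-1}$ and $h_{t-s_i}$ as in the proof of Lemma~\ref{lemLoc}. Thus $|\xi_i-\xi_{i-1}|\leq s_i$. Define the windows
\begin{equation}
I_1=[-8t,8t],\qquad I_i=[\xi_{i-1}-3s_{i-1},\xi_{i-1}+3s_{i-1}]\quad(i\geq2),
\end{equation}
and $I_0=[-10t,10t]$. The $2s_i$-neighborhood of $I_i$ is contained in $I_{i-1}$. Consider the events
\begin{equation}
\begin{aligned}
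{\cal E}_i&=\{|h_{t-s_{i+1}}-f_i|\leq s_i^{3/4}+1\textrm{ on }I_i\},\\
{\cal E}'_i&=\{|h_t-h_{t-s_{i+1}}|\leq Ks_{i+1}\textrm{ on }I_i\}.
\end{aligned}
\end{equation}
The window $I_i$ is random, but it is known at the start of the $i$th step and its length is polynomial in $s_i$. Theorem~\ref{thmMin} holds for \emph{every} initial condition. So, by the Markov property and Lemma~\ref{lemSpeed}, both events hold w.o.p.\ in $s_i$. Consequently
\begin{equation}\label{eqGood}
\Pb\Big(\bigcap_{i\leq m}{\cal E}_i\cap{\cal E}_i'\Big)\geq1-C_As_m^{-A}.
\end{equation}

On this event we apply Lemma~\ref{lemLoc} repeatedly. The first step costs $3\sqrt{\e^2t/T_1}<5\e$ in the slope, and step $i+1$ costs at most $5s_i^{-1/16}$. For $n_0$ large the latter terms add up to less than $\e$. Hence, for $i\leq m$,
\begin{equation}\label{eqShockI}
f_i\textrm{ is a }6\e\textrm{-shock on }I_i\textrm{ with kink }\xi_i,\qquad |h_t-f_i|\leq Cs_{i+1}\textrm{ on }I_i.
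\end{equation}

On $I_i$, the function $f_i(x)+\rho_*x$ has slope at least $\Delta/4$ to the left of $\xi_i$ and at most $-\Delta/4$ to its right. Moreover $\xi_i\in[-2t,2t]$. So $X\in I_i$ implies
\begin{equation}\label{eqXxi}
|X-\xi_i|\leq Cs_{i+1},
\end{equation}
which in turn implies $X\in I_{i+1}$. Since $X\in I_1$, \eqref{eqXxi} holds for all $i\leq m$. With the convention $s_0=5t$, \eqref{eqShockI} and \eqref{eqXxi} give
\begin{equation}\label{eqScaleI}
|h_t(X+x)-h_t(X)-\Lambda(x)|\leq6\e|x|+Cs_{i+1}\quad\textrm{for }|x|\leq s_{i-1}.
\end{equation}

For (a) it suffices to prove $\Pb(W>Cn)\leq C_An^{-A}$ for $n_0\leq n\leq t$. Let $m$ be the last index with $s_m\geq n$. For $|x|\leq s_{m-1}$ we use \eqref{eqScaleI} with $i=m$ and $s_{m+1}<n$. For $s_i<|x|\leq s_{i-1}$ with $i<m$ we use it together with $Cs_{i+1}\leq\e|x|$. Thus $W\leq Cn$ on the event in \eqref{eqGood}.

For (b) let $m$ be the first index with $s_m\leq n$, and let $\tau=s_{m+1}$. Then $s_m\geq n^{7/8}$, $\tau\leq n^{7/8}$ and $[\xi_m-2n,\xi_m+2n]\subset I_m$. The site $\xi_m$ and the event ${\cal E}_1\cap\dots\cap{\cal E}_m$ are known at time $t-\tau$. On this event, in every subinterval of $I_m$ of length $8K\tau$ not containing $\xi_m$, the height $h_{t-\tau}$ is within $C(\e\tau+\tau^{6/7})$ of a linear function with slope $-\rho_-$ or $-\rho_+$. Cut $[\xi_m-n,\xi_m+n]$ into blocks of $\lfloor\tau\rfloor$ sites. For small $\e$ and large $n$, Lemma~\ref{lemLocEq} applies to all blocks except boundedly many near $\xi_m$. The exceptional blocks, and the shift from $\xi_m$ to $X$ allowed by \eqref{eqXxi}, change the average by $\Or(\tau/n)$. This proves (b).
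\end{proof}

\paragraph{III. Zooming in on the shock.}
There are exactly two minimizers in \eqref{eqHL} at $(x_0,t_0)$. Differentiating the minimum we obtain, as $r\to0$ and uniformly for bounded $(x,s)$,
\begin{equation}\label{eqBlowUp}
\begin{aligned}
S_{t_0+rs}f(x_0+rx)-S_{t_0}f(x_0)&=r\min_\pm\{-\rho_\pm x+j(\rho_\pm)s\}+o(r)\\
&=r\big(\Lambda(x-vs)+\rho_-\rho_+s\big)+o(r).
\end{aligned}
\end{equation}
In particular, for small $r_0$, the point $x_0$ is the only maximizer of $S_{t_0}f(x)+\rho_*x$ on $[x_0-r_0,x_0+r_0]$. By Theorem~\ref{thmMin}, for each fixed $s>0$, $N^{-1}h_{Ns}(N\cdot)\to S_sf$ locally uniformly in probability. Hence $X_N/N\to x_0$ in probability.

Given $\e\leq\Delta/28$, choose $r<\min\{t_0,r_0/4\}$ small and move the origin of space-time to $(\lfloor N(x_0-vr)\rfloor,N(t_0-r))$. By \eqref{eqBlowUp} with $s=-1$, the hypothesis of Proposition~\ref{propSharp} holds with $t=rN$, with probability tending to one. Since $|v|\leq1$, with probability tending to one $X_N$ is also the site $X$ of that proposition. On the event $\{W\leq\e n\}$, the density in the $m$ sites on either side of $X$ differs from $\rho_\pm$ by at most $8\e+\Or(1/m)$, for all $n\leq m\leq rN$. As $\e$ is arbitrary, the two parts of the proposition give the two parts of Theorem~\ref{ThmSharp}.\qed

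\section{Proof of Theorem~\ref{ThmFluct}}\label{SectFluct}
We proceed as follows.
\begin{enumerate}
\item The height is the minimum of two stationary heights up to an error which is much smaller than $\sqrt t$, see Proposition~\ref{propDecomp}.
\item The position of the shock can then be read off from the initial data along the two characteristics.
\item Averaging over the starting point of the shock shows that the second class particle stays with it, see Proposition~\ref{propSecond}.
\end{enumerate}
Let $\eta_0^-\leq\eta_0^+$ be a product coupling of $\nu_{\rho_-}$ and $\nu_{\rho_+}$. For $z\in\Z$, let $\eta_0^z$ agree with $\eta_0^-$ on $\{x\leq z\}$ and with $\eta_0^+$ on $\{x>z\}$. Our process is $\eta=\eta^0$. We normalize the heights by $h_0(0)=h_0^\pm(0)=0$.

\paragraph{I. Decomposition into two stationary problems.}
At all times $\eta^-\leq\eta\leq\eta^+$. Moreover $h=h^-$ far to the left and $h=h^+$ far to the right. Therefore
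\begin{equation}\label{eqCount}
h^-_t(x)-h_t(x)=\sum_{y\leq x}(\eta_t-\eta_t^-)(y),\qquad h^+_t(x)-h_t(x)=\sum_{y>x}(\eta^+_t-\eta_t)(y).
\end{equation}
In particular $h\leq\min\{h^-,h^+\}$, with equality at time $0$. For TASEP the equality persists.

\begin{prop}[Decomposition]\label{propDecomp}
Let $\beta>5/12$. Then w.o.p.\ in $t$, for all $x\in\Z$,
\begin{equation}
0\leq\min\{h_t^-(x),h_t^+(x)\}-h_t(x)\leq t^\beta.
\end{equation}
\end{prop}

The reason is that, by concavity of $j$, a stationary height of intermediate density grows faster than the corresponding average of $h^-$ and $h^+$. We first quantify this.

\begin{lem}\label{lemStep}
Let $\alpha\in[0,1]$, $\hat\alpha=\min\{\alpha,1-\alpha\}$ and $g=(1-\alpha)h^-+\alpha h^+$. For $\e>0$, $s\geq\tau\geq1$ and $x\in\Z$, w.o.p.\ in $\tau$,
\begin{equation}\label{eqStep}
(g-h)_s(x)\leq\max_{|y-x|\leq K\tau}(g-h)_{s-\tau}(y)-\tfrac12\Delta^2\hat\alpha\tau+\tau^\e\big(\tau^{5/12}+\sqrt{\hat\alpha\tau}\big).
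\end{equation}
\end{lem}
\begin{proof}
Let $\alpha\leq1/2$ and $\rho=\rho_-+\alpha\Delta$. We move the origin to $(x,s-\tau)$ and subtract constants so that $h^\pm_0(0)=0$. We write $\approx$ for equality, w.o.p., up to an error of the form of the last term in \eqref{eqStep}. Define $\eta'_0$ by filling each hole of $\eta^-_0$ independently with probability $\alpha\Delta/(1-\rho_-)$, and set $h'_0(0)=0$. Then $\eta'_0$ has law $\nu_\rho$ and $\eta'_0-\eta^-_0$ has law $\nu_{\alpha\Delta}$. We center each stationary height with its own density and put $\bar g=(1-\alpha)\bar h^-+\alpha\bar h^+$.

By Lemma~\ref{lemWalk}, $\bar h'_0\approx\bar h_0^-$ on $[-K\tau,K\tau]$. By the same lemma and Proposition~\ref{propStat}, $\bar h^\pm=\Or(\tau^{1/2+\e})$ on this interval at time $0$, and also at the point $(0,\tau)$. Since $\alpha\sqrt\tau\leq\sqrt{\alpha\tau}$, we have $\bar g\approx\bar h^-$ at all these points. The characteristics of $\eta'$ and $\eta^-$ through $(0,\tau)$ start at distance $2\alpha\Delta\tau$ from each other. Hence the same two estimates give
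\begin{equation}
\bar h'_\tau(0)\approx\bar h_0'((2\rho-1)\tau)\approx\bar h_0^-((2\rho-1)\tau)\approx\bar h_0^-((2\rho_--1)\tau)\approx\bar h_\tau^-(0)\approx\bar g_\tau(0).
\end{equation}
Now $j(\rho)-(1-\alpha)j(\rho_-)-\alpha j(\rho_+)=\alpha(1-\alpha)\Delta^2$. Undoing the centering, we get $h'_0\approx g_0$ on $[-K\tau,K\tau]$ and $h'_\tau(0)\approx g_\tau(0)+\alpha(1-\alpha)\Delta^2\tau$. Lemma~\ref{lemComp} for the pair $(h',h)$ yields \eqref{eqStep}. For $\alpha>1/2$ we instead remove each particle of $\eta_0^+$ with probability $(1-\alpha)\Delta/\rho_+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propDecomp}]
Fix $\beta\in(5/12,1/2)$ and a small $\e_0>0$, and let $d=t^{\e_0}$. It suffices to prove the bound $Cd\,t^\beta$. By Lemma~\ref{lemSpeed} we may take $t$ integer. Write $u=h^--h$ and $k=h^--h^+$. The quantity to be bounded is $u-k_+$, where $k_+=\max\{k,0\}$. Define
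\begin{equation}
\Psi(k)=k_+-\frac d{2\beta}\big[(1+|k|/d)^\beta-1\big].
\end{equation}
This function is convex and continuously differentiable. With $\alpha(k)=\Psi'(k)\in(0,1)$ we have
\begin{equation}\label{eqPsi}
\hat\alpha(k)=\tfrac12(1+|k|/d)^{\beta-1},\qquad \Psi''(k)=(1-\beta)\frac{\hat\alpha(k)}{d+|k|}.
\end{equation}

Let $\gamma\leq1/6K$ be a small constant and let $\e<\min\{\beta-5/12,\beta/2\}$. W.o.p.\ in $t$, the conclusions of Lemma~\ref{lemSpeed} and Lemma~\ref{lemStep} hold simultaneously for all sites of size $\Or(t)$, all integer times up to $t$, all durations $d$ or $\tau\in\Z\cap[\gamma d/2,t]$, and all $\alpha=\alpha(k)$ with integer $k=\Or(t)$. We work on this event. By \eqref{eqCount}, at time $s$ we then have $u=k_+$ for $|x|>K\max\{s,d\}+1$. Also, for $|x|\leq3Kt$,
\begin{equation}\label{eqKbound}
|u_s(x)|,\ |k_s(x)|\leq|x|+2K\max\{s,d\}.
\end{equation}

Let $(x,s)$ maximize $u-\Psi(k)$ among the integer points with $|x|\leq3Kt$ and $0\leq s\leq t$. Since $u-k_+\leq u-\Psi(k)$, it is enough to bound this maximum by $Cd\,t^\beta$. Write $k^*=k_s(x)$.

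\emph{Case 1: $u=k_+$ at $(x,s)$.} The maximum equals $k^*_+-\Psi(k^*)\leq Cd\,t^\beta$.

\emph{Case 2: $u>k_+$ at $(x,s)$ and $s<d$.} Then $|x|\leq2Kd$, and by \eqref{eqKbound} the maximum is at most $Cd$.

\emph{Case 3: $u>k_+$ at $(x,s)$ and $s\geq d$.} We show that this is impossible for large $t$. Here $|x|\leq Ks+1$ and $|k^*|\leq4Ks$. Set $\alpha=\alpha(k^*)$ and $\tau=\lfloor\gamma(d+|k^*|)\rfloor\leq s$. For $|y-x|\leq K\tau$, the point $(y,s-\tau)$ belongs to the domain of maximization. The value of $k$ there satisfies $|k-k^*|\leq3K\tau\leq(d+|k^*|)/2$. By \eqref{eqPsi},
\begin{equation}
\Psi(k)\leq\Psi(k^*)+\alpha(k-k^*)+C\gamma\hat\alpha\tau,
\end{equation}
with $C$ independent of $\gamma$. Note that $u-\alpha k=g-h$. By maximality,
\begin{equation}
(g-h)_{s-\tau}(y)\leq(g-h)_s(x)+C\gamma\hat\alpha\tau.
\end{equation}
Choose $\gamma$ so that $C\gamma\leq\Delta^2/4$. Then \eqref{eqStep} gives
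\begin{equation}
\tfrac14\Delta^2\hat\alpha\tau\leq\tau^\e\big(\tau^{5/12}+\sqrt{\hat\alpha\tau}\big).
\end{equation}
But $\hat\alpha\tau\geq c\,\tau^\beta$ by \eqref{eqPsi}, and $\tau\geq\gamma d/2\to\infty$. This contradicts the choice of $\e$.
\end{proof}

\paragraph{II. The position of the shock.}
Fix $\beta\in(5/12,1/2)$ and a small $\e>0$. The integer-valued function $k_t=h_t^--h_t^+$ has increments $0$ or $1$ and tends to $\pm\infty$ at $\pm\infty$. Let $x_t^*$ be its leftmost zero. Since $v-(1-2\rho_\pm)=\pm\Delta$, Proposition~\ref{propStat} gives, w.o.p.,
\begin{equation}
k_t(vt)=\bar h_0^-(-\Delta t)-\bar h_0^+(\Delta t)+\Or(t^\beta)=\Sigma_t+\Or(t^\beta).
\end{equation}
By Lemma~\ref{lemWalk}, w.o.p.\ $|\Sigma_t|\leq t^{1/2+\e}$ and
\begin{equation}\label{eqIncr}
|h_t^\pm(x')-h_t^\pm(x)+\rho_\pm(x'-x)|\leq t^\e(1+|x'-x|^{1/2})\quad\textrm{for all }x,x'\in[-3t,3t].
\end{equation}
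Thus $k_t$ has slope $\Delta$ up to the error in \eqref{eqIncr}, and $x_t^*=vt-\Sigma_t/\Delta+\Or(t^\beta)$.

Let $X^z_t$ be the leftmost integer maximizer of $h^z_t(x)+\rho_*x$ on $[z-2t,z+2t]$. We use $h\leq h^-$ to the left of $x_t^*$, $h\leq h^+$ to its right, and Proposition~\ref{propDecomp} at $x_t^*$. With \eqref{eqIncr} this gives, for $|x|\leq2t$,
\begin{equation}
h_t(x)+\rho_*x\leq h_t(x_t^*)+\rho_*x_t^*+Ct^\beta-\tfrac14\Delta|x-x_t^*|.
\end{equation}
Therefore, w.o.p.,
\begin{equation}\label{eqPosition}
X_t^0=x_t^*+\Or(t^\beta)=vt-\Sigma_t/\Delta+\Or(t^\beta).
\end{equation}

\paragraph{III. The second class particle.}
Let ${\cal D}=\{z\,|\,\eta_0^+(z)>\eta_0^-(z)\}$. For $z\in{\cal D}$, the processes $\eta^{z-1}\geq\eta^z$ differ at a single site $Q_t^z$. Conditionally on the event $\{0\in{\cal D}\}$, which has probability $\Delta$, $Q^0_t$ is the second class particle $Q_t$. For $m\geq1$, the discrepancies between $\eta_t^0$ and $\eta_t^m$ are exactly the distinct sites $Q_t^z$ with $z\in{\cal D}\cap[1,m]$. We now average over $z$, in the spirit of~\cite{FKS91,Fe92}.

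\begin{prop}\label{propSecond}
The family $\{Q_t-X^0_t,\ t\geq1\}$ is tight.
\end{prop}
\begin{proof}
Fix $\e\leq\Delta/28$ and $1\leq m\leq t$, and drop the index $t$. Let $W^z$ be the width \eqref{eqW} of $h^z$ around $X^z$. The hypothesis of Proposition~\ref{propSharp} fails with probability at most $Ce^{-ct}$, and $W^z\leq5t$. So $\E W^z\leq C_\e$, uniformly in $t$ and $z$.

For $1\leq z\leq m$ let $L_z=X^z-X^0$, so that $|L_z|\leq5t$. Let $M_z\leq z$ be the number of discrepancies between $\eta^0$ and $\eta^z$ in $(X^0,X^z]$, with $M_z=0$ if $L_z\leq0$. Consider
\begin{equation}
\big[h^0(X^0)-h^0(X^z)\big]-\big[h^z(X^0)-h^z(X^z)\big].
\end{equation}
This equals $M_z$ if $L_z\geq0$, and it is at most $0$ if $L_z<0$. By \eqref{eqW}, it differs from $-\Lambda(L_z)-\Lambda(-L_z)=\Delta|L_z|$ by at most $14\e|L_z|+W^0+W^z$. Hence
\begin{equation}\label{eqLM}
(\Delta-14\e)|L_z|\leq M_z+W^0+W^z.
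\end{equation}
A first consequence is $\Pb(|L_z|>4m/\Delta)\leq C_\e/m$.

By translation invariance $\E L_m=m$, so \eqref{eqLM} also gives $\E M_m\geq(\Delta-14\e)m-C_\e$. The expected total number of discrepancies between $\eta^0$ and $\eta^m$ is $\Delta m$. Thus, on average, at most $14\e m+C_\e$ of them lie outside $(X^0,X^m]$. For the others, $|Q^z-X^z|\leq|L_m|+|L_z|$. Summing over $z$ and using translation invariance again,
\begin{equation}
\Pb\big(0\in{\cal D},\ |Q^0-X^0|>8m/\Delta\big)\leq14\e+C_\e/m\quad\textrm{for all }t\geq m.
\end{equation}
We take first $\e$ small and then $m$ large. For $t\leq m$ tightness follows from Lemma~\ref{lemSpeed}.
\end{proof}

\paragraph{IV. Conclusion.}
Proposition~\ref{propSecond} and \eqref{eqPosition} prove part (b). The Brownian limit follows because $\Sigma_t$ is a sum of independent variables, with variance $(j(\rho_-)+j(\rho_+))\Delta t+\Or(1)$.

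By \eqref{eqCount} and Proposition~\ref{propDecomp}, the following holds w.o.p.:
\begin{equation}\label{eqTwoSides}
\begin{gathered}
\textrm{apart from at most }2t^\beta\textrm{ sites,}\\
\eta_t=\eta_t^-\textrm{ on }(-\infty,x_t^*]\quad\textrm{and}\quad\eta_t=\eta_t^+\textrm{ on }(x_t^*,\infty).
\end{gathered}
\end{equation}
In part (a), the range $t\geq n$ is covered by Propositions~\ref{propSharp}(b) and~\ref{propSecond}. For $t\leq n$, the distances $|Q_t-vt|$ and $|x^*_t-vt|$ and the number of exceptional sites in \eqref{eqTwoSides} are $o(n)$ in probability, uniformly in $t$. The claim then follows from the ergodic theorem for $\eta_t^\pm$.

For part (c) it suffices to consider increasing local functions $F$, since they span all local functions. The configuration $\theta_1\eta_t^0$ has the law of $\eta_t^{-1}$, and $\eta_t^{-1}\geq\eta^0_t$. So $y\mapsto\E F(\theta_y\eta_t)$ is nondecreasing. Its value at $y=\lfloor vt+a\sqrt t\rfloor$ therefore lies between its averages over $[y-\ell,y]$ and over $[y,y+\ell]$. Choose $t^\beta\ll\ell\ll\sqrt t$. Since $\sigma>0$, Step~II shows that $\Pb(x_t^*<y-2\ell)\to q$ and $\Pb(x_t^*>y+2\ell)\to1-q$. By \eqref{eqTwoSides} and the ergodic theorem for $\eta_t^\pm$, both averages converge to $q\,\nu_{\rho_+}(F)+(1-q)\,\nu_{\rho_-}(F)$. This proves Theorem~\ref{ThmFluct}.\qed

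\appendix
\section{Two elementary bounds}

\begin{lem}\label{lemSpeed}
There is a constant $K\geq1$ such that, for $y\in\Z$ and $\tau\geq1$, the following holds outside an event of probability at most $Ce^{-c\tau}$ which depends only on the clocks. For every initial condition and all $s\leq\tau$, we have $|h_s(y)-h_0(y)|\leq K\tau$, and $h_s(y)$ is determined by the clocks and by $h_0$ on $[y-K\tau,y+K\tau]$. A discrepancy located at $y$ at time $0$ or at time $\tau$ stays in this interval during $[0,\tau]$.
\end{lem}
\begin{proof}
The number of rings of clocks crossing the bond $(y,y+1)$ is Poisson with mean $\Or(\tau)$. Information and discrepancies travel along time-ordered chains of rings in which consecutive rings share a site. The expected number of such chains of length $m$ which start or end within distance $R$ of $y$ is at most $(C\tau)^m/m!$. Each ring spans a distance of at most $R$. We take $m$ to be a large multiple of $\tau$.
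\end{proof}

\begin{lem}\label{lemWalk}
Under $\nu_\rho$, for all $m\geq1$ and $a\geq1$,
\begin{equation}
\Pb\Big(\Big|\sum_{x=1}^m(\eta(x)-\rho)\Big|\geq a(1+\sqrt{m\rho})\Big)\leq2e^{-a/4}.
\end{equation}
\end{lem}
This is Bernstein's inequality for variables bounded by one with total variance at most $m\rho$.

\end{document}
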